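\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\prf}{\noindent{\bf Proof.}\;\;}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bu}{\mathbf u}
\newcommand{\bq}{\mathbf q}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\spec}{spec}
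\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Validity of the multiphase Whitham equations for the KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that slowly modulated finite-gap waves of the KdV equation evolve according to the Whitham equations. The result holds in every genus, for bounded initial data that are close in $L^2$ to a modulated wave, as long as the Whitham solution stays smooth and its branch points stay distinct. Neither analyticity nor nonresonance is assumed. The proof uses a relative entropy attached to the local spectral curve. Its lower bound and the bound for its production both come from a polarization of the equation of the curve.
\end{abstract}

\maketitle

\section*{Introduction}

The Korteweg--de Vries equation with small dispersion
\begin{equation}\label{kdve}
u_T=6uu_X-\e^2u_{XXX}
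\end{equation}
has exact $g$-phase solutions $U(\theta+(kX+\omega T)/\e;E)$ for every $g$. Here $U$ is a function on $\T^g=\R^g/\mathbb Z^g$, the numbers $E=(E_0<\dots<E_{2g})$ are the branch points of a hyperelliptic curve, and $k,\omega\in\R^g$ depend on $E$. Averaging predicts that slowly varying branch points obey the equations
\begin{equation}\label{wh}
\partial_TE_i=v_i(E)\,\partial_XE_i,\qquad i=0,\dots,2g.
\end{equation}
They were derived by Whitham \cite{Wh} for $g=1$ and by Flaschka, Forest and McLaughlin \cite{FFM} for all $g$; see also \cite{DM,Kr}. These derivations are formal, and they lead to the following

\begin{problem}
Let $E(X,T)$ be a smooth solution of \eqref{wh}. Suppose that a solution of \eqref{kdve} is close at $T=0$ to a modulated wave with parameters $E(X,0)$. Prove that it remains close to a modulated wave with parameters $E(X,T)$ on a time interval independent of $\e$.
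\end{problem}

We solve this problem for $X\in\R/\mathbb Z$ and every $g$. Closeness is measured by
\begin{equation}\label{D}
\cD(u;E)=\inf_\theta\int_0^1\Bigl(|u-U(\theta;E)|^2+|\e\theta_X-k(E)|^2\Bigr)dX,
\end{equation}
where $\theta$ runs over the $H^1$ maps $\R/\mathbb Z\to\T^g$. Theorem \ref{main} states that $\cD(T)\le C(\cD(0)+\e^{1/2})$ for all bounded initial data, on any interval $[0,T_*]$ where $E$ is smooth and the $E_i$ are distinct. It does not cover the opening or closing of gaps, and it controls the phase only through its gradient. The exponent $1/2$ is not claimed to be optimal.

Lax and Levermore \cite{LL}, Venakides \cite{Ve}, and Deift, Venakides and Zhou \cite{DVZ} obtained \eqref{wh} by the inverse spectral method. Their results describe the birth of oscillations, but they concern special classes of nonoscillatory initial profiles. For general modulations, validity theorems are known for plane waves of nonlinear Schr\"odinger equations \cite{DuS,BKS,BKZ}. Those waves are orbits of a symmetry group and become constants in suitable variables. Recently Bukieda and de Rijk \cite{BdR} proved the nonlinear stability of a fixed cnoidal wave under localized perturbations. To our knowledge, Problem 1 has been open even for $g=1$.

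We use the relative entropy method of Dafermos, DiPerna and Yau \cite{Da,Di,Ya}. It requires an answer to

\begin{problem}
Find a conserved functional which bounds the squared distance to the $g$-gap torus uniformly in the period, and whose production under the modulation \eqref{wh} is quadratic in this distance.
\end{problem}

This problem is solved in Sections \ref{slow} and \ref{svar}. One ingredient resembles an idea of Buchstaber and Shorina \cite{BS}. They recover the spectral curve locally, from a quadratic identity for a generating polynomial, and then polarize this identity to get the second logarithmic derivatives of their $w$-function. We polarize the same identity in the potential instead of the spectral parameter. Applied to two points of the torus, the polarization gives coordinates in which a trace formula becomes a perfect square. Applied to a variation of the Lax pair, it concentrates the first variation of the entropy production at a single branch point, where the speed $v_i$ cancels it.

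Several other ingredients have precedents. Combinations of KdV integrals were used as Lyapunov functionals for a fixed period in \cite{La,ND}. Trace formulas with nonnegative terms are the basis of \cite{KS,DKS}, and Yuditskii \cite{Yu} introduced one pole in each gap into this theory. Conservation laws at a fixed spectral parameter were exploited in \cite{KV}. Squared eigenfunctions were applied to averaging in \cite{Kr}.

\section{Preliminaries}

We collect the standard facts used below. For finite-gap theory we refer to \cite{IM,BBEIM,GH}. All potentials are real.

In the variables $x=X/\e$, $t=T/\e$ equation \eqref{kdve} becomes
\begin{equation}\label{kdv}
u_t=6uu_x-u_{xxx}.
\end{equation}
It is the compatibility condition of the system
\begin{equation}\label{lax}
-\psi_{xx}+u\psi=\la\psi,\qquad \psi_t=(2u+4\la)\psi_x-u_x\psi .
\end{equation}
We write this system as $d\Psi=\A\Psi$, where $\Psi=(\psi,\psi_x)^\top$ and $\A$ is a $1$-form in $(x,t)$ with traceless matrix coefficients, polynomial in $\la$.

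Let $u$ be smooth and periodic in $x$, and let $\av{\cdot}$ denote the mean over a period. The spectrum of $H=-\partial_x^2+u$ in $L^2(\R)$ does not depend on $t$. For $\la\notin\spec H$ let $m=\psi_x/\psi$, where $\psi$ decays at $+\infty$. This Weyl function is periodic in $x$, maps $\C_+$ to itself, and satisfies
\begin{equation}\label{ric}
m_x=u-\la-m^2,\qquad m_t=j_x,\qquad j=(2u+4\la)m-u_x .
\end{equation}
Thus the form $\chi=m\,dx+j\,dt$ is closed. Put $\kappa=\sqrt{-\la}$, $\re\kappa>0$. As $\la\to-\infty$,
\begin{equation}\label{ser}
m\sim-\kappa-\frac u{2\kappa}-\frac{u_x}{4\kappa^2}+\frac{u^2-u_{xx}}{8\kappa^3}+\cdots ,
\end{equation}
and this formal series also satisfies \eqref{ric}.

The function $\Pi=\av m$ is continuous in $\overline{\C_+}$, and the mean of \eqref{ser} is its asymptotic expansion uniformly there \cite{MO}. On the real axis $\Pi=-\gamma+i\pi N$. Here $\gamma\ge0$, and $N$ is nondecreasing and vanishes below the spectrum. Moreover,
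\begin{equation}\label{ids}
\pi N(\la)\le1+\av{|u-\la|},\qquad \pi^2\frac{d(N^2)}{d\la}\ge1\quad\text{a.e. on }\spec H .
\end{equation}
The first inequality follows from the Pr\"ufer equation; for the second see \cite{DS}.

Now let $g\ge1$ and $R=\prod_{i=0}^{2g}(\la-E_i)$. The gaps are $I_0=(-\infty,E_0)$ and $I_j=(E_{2j-1},E_{2j})$, $1\le j\le g$. Let $\Sigma$ be their complement in $\R$. Let $y\sim\la^g\kappa$ be the branch of $\sqrt{-R}$ on $\C\setminus\Sigma$. Boundary values are always taken from $\C_+$. The isospectral torus consists of the real polynomial matrices
\begin{equation}\label{curve}
A=\begin{pmatrix}-G&F\\-K&G\end{pmatrix},\qquad FK-G^2=R,
\end{equation}
where $F,K$ are monic of degrees $g,g+1$, $\deg G<g$, and $F$ has one zero $\mu_j$ in each $\overline{I_j}$, $j\ge1$. It has the following properties.

(i) The points $(\mu_j,G(\mu_j))$ identify it with the product of the $g$ compact ovals of the curve $y^2=-R$. The Abel map gives a coordinate $\theta\in\T^g$ on it, smoothly in $E$. Put $U=\sum E_i-2\sum\mu_j$. Then $u=U(\theta+kx+\omega t;E)$ solves \eqref{kdv}, and along this solution
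\begin{equation}\label{Fflow}
F_x=2G,\qquad G_x=(u-\la)F+K,\qquad F_t=(2u+4\la)F_x-2u_xF .
\end{equation}
Also $U=\bar U(E)-2(k\cdot\partial_\theta)^2\log\Theta$, where $\Theta>0$ is a theta function on $\T^g$.

(ii) By \eqref{Fflow}, the equation of the curve reads
$$\tfrac12FF_{xx}-\tfrac14F_x^2+(\la-u)F^2=R.$$
Up to normalization this is formula (4.1) of \cite{BS}. As observed there, it expresses the coefficients of $F$ recursively as differential polynomials in $u$. Hence a finite jet of $u$ at one point embeds $\T^g$ into a Euclidean space.

(iii) The spectrum of such a potential is $\Sigma$. The solutions decaying at $+\infty$ and $-\infty$ have logarithmic derivatives $m_\theta$ and $-n_\theta$, where
$$m_\theta=\frac{G-y}F,\qquad n_\theta=\frac{-G-y}F .$$
Both functions map $\C_+$ to itself, and $n_\theta=-\overline{m_\theta}$ in the interior of $\Sigma$. The vectors $\mathbf e=(1,m_\theta)^\top$ and $\mathbf e^*=(1,-n_\theta)^\top$ span $\ker(A+y)$ and $\ker(A-y)$. Since $R$ has simple roots, $A(\la)$ never vanishes. So these kernels are lines which depend smoothly on $\theta$ and on the point of the curve, including the branch points.

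(iv) Let $dp=P\,d\la/(2y)$ and $dq=6\tilde P\,d\la/y$, where $P=\la^g+\cdots$ and $\tilde P=\la^{g+1}-\frac12(\sum E_i)\la^g+\cdots$ are the polynomials for which both differentials have zero integrals over $I_1,\dots,I_g$. The zeros of $P$ lie in the open gaps. The speeds in \eqref{wh} are
$$v_i=\frac{dq}{dp}(E_i)=\frac{12\tilde P(E_i)}{P(E_i)}.$$

(v) Fix $i$, put $z^2=\la-E_i$, and let $p(z),q(z)$ be the primitives vanishing at $z=0$. The Its--Matveev formula gives a function $\phi(\theta,z)$, smooth in $\theta\in\R^g$ and $E$ and holomorphic near $z=0$, such that
$$\psi=\phi(\theta+kx+\omega t,z)\,e^{p(z)x+q(z)t}$$
solves \eqref{lax} and $\phi(\theta,0)^2=F(E_i)$. An integer shift of $\theta$ changes $\phi$ at most by a sign.

\section{Polarization of the equation of the curve}

For traceless matrices put $\cQ(A,B)=\operatorname{tr}(AB)$. Equation \eqref{curve} says that $\cQ(A,A)=2y^2$, so $\cQ$ is its polarization. Let $A,\tilde A$ correspond to $\theta,\tilde\theta$, and let $B$ be any traceless matrix. Using $m_\theta n_\theta=-K/F$, one checks that
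\begin{gather}
2y^2-\cQ(A,\tilde A)=-\det(A-\tilde A)=-F\tilde F\,(m_\theta-m_{\tilde\theta})(n_\theta-n_{\tilde\theta}),\label{pol}\\
\cQ(A,B)=F\det(\mathbf e^*,B\mathbf e).\label{pol2}
\end{gather}

\begin{lem}\label{coord}
For any $c_j\in I_j$ the map $\theta\mapsto(m_\theta(c_1),\dots,m_\theta(c_g))$ is a diffeomorphism of $\T^g$ onto $(\mathbb{RP}^1)^g$.
\end{lem}

\prf Expression \eqref{pol} is a real polynomial of degree less than $2g$. In the interior of $\Sigma$ it equals $F\tilde F|m_\theta-m_{\tilde\theta}|^2\ge0$. So, unless it vanishes identically, it has an even number of zeros in each $\overline{I_j}$, $j\ge1$, counting multiplicities.

Suppose $\theta$ and $\tilde\theta$ have the same image. Then $A-\tilde A$ has a kernel at each $c_j$, and the polynomial has at least $2g$ zeros. Hence it is zero, and $m_\theta=m_{\tilde\theta}$ on $\Sigma$. Taking imaginary and real parts gives $F=\tilde F$ and $G=\tilde G$.

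Let $\delta\theta$ lie in the kernel of the differential. Differentiating $(A+y)\mathbf e=0$ with a smooth choice of the eigenvector shows that $\delta A(c_j)$ has a kernel. The same argument applies to $-\det\delta A$, which equals $F^2|\delta m_\theta|^2$ on $\Sigma$, and gives $\delta\theta=0$. An injective immersion between compact connected manifolds of equal dimension is a diffeomorphism. \qed

Let $Y$ be the vector field on $\T^g$ defined by $Ym_\theta(c_j)=1$ for all $j$. It is smooth, because $\partial/\partial m$ is smooth on $\mathbb{RP}^1$. It depends continuously on $E$ and $c$.

\begin{cor}\label{feed}
Let $u$ be smooth and periodic, with $c_j\notin\spec H$ for all $j$. Define a periodic path $\theta(x)$ by $m_{\theta(x)}(c_j)=m(x,c_j)$, and put $f=u-U(\theta)$. Then
$$\theta_x=k+f\,Y(\theta).$$
\end{cor}

\prf Compare \eqref{ric} with $k\cdot\partial_\theta m_\theta=U-\la-m_\theta^2$ at the points $c_j$. \qed

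\section{A relative entropy associated with the curve}

Fix a compact set $\cK$ of vectors $E$ with distinct ordered entries, and $M$ such that $|U|\le M$ for $E\in\cK$. Put $\tau=\sqrt{2M+1}$. Choose distinct real $\la_1,\dots,\la_{2g}$ with $\sqrt{-\la_l-M}\ge2\tau+1$. Constants $C$ may depend on these data, but never on the period or on $\e$.

Call $u$ \emph{admissible} if $u=w_x+w^2-M-1$ for some periodic $w$ of class $H^1$. Then $H\ge-M-1$. A smooth periodic $u$ with $H\ge-M$ is admissible, with $w=m(\cdot,-M-1)$.

For admissible $u$ the functions $m_l=m(\cdot,\la_l)$ are given by
\begin{equation}\label{sinh}
m_l=w-a_le^{s_l},\qquad \partial_xs_l=2a_l\sinh s_l-2w,\qquad a_l=\sqrt{-\la_l-M-1}.
\end{equation}
Indeed, the equation for $s_l$ is monotone and has a unique periodic solution. The resulting $m_l$ solves the Riccati equation and has the negative mean $-a_l\av{\cosh s_l}$, so it is the Weyl function. Integration by parts gives
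\begin{equation}\label{apr}
\av{w^4}\le\av{(u+M+1)^2},\qquad a_l^2\av{\sinh^2s_l}\le\av{w^2},\qquad \av{m_l^2}=\av u-\la_l .
\end{equation}
If a periodic function $\hat s$ satisfies $\hat s_x=2a_l\sinh\hat s-2w+h$, then
\begin{equation}\label{contr}
\av{|w-a_le^{\hat s}-m_l|}\le2a_l\av{|\sinh\hat s-\sinh s_l|}\le\av{|h|}.
\end{equation}
To get the last inequality, subtract the equations and multiply by $\operatorname{sgn}(\hat s-s_l)$.

For a function $\varphi$ which is meromorphic near the $\la_l$ and is given at infinity by a series in $\kappa^{-1}$, put
$$\Res\varphi=\sum_l\res_{\la_l}\varphi+(\text{the coefficient of }\kappa^{-2}).$$
If $\varphi$ is rational in $\la$, this is minus the sum of its other finite residues. For $\Omega=y\rho$ with rational $\rho$ define
$$\chi[\Omega]=\Res(\chi\,\Omega)=\cH[\Omega]\,dx+\cJ[\Omega]\,dt,$$
using \eqref{ser} at infinity. By \eqref{ric}, $\partial_t\cH[\Omega]=\partial_x\cJ[\Omega]$.

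Let $S$ be the monic polynomial of degree $g$ such that
\begin{equation}\label{Om}
\Omega_E=\frac{y\,S(\la)}{\prod_l(\la-\la_l)}\quad\text{satisfies}\quad\int_{I_j}\Omega_E\,d\la=0,\qquad 1\le j\le g .
\end{equation}
These conditions force a zero in each $I_j$, so no nonzero polynomial of lower degree satisfies them. Hence $S$ exists, is unique and smooth in $E$, and has one zero $c_j^*$ in each $I_j$. Since $\Omega_E=\kappa+O(\kappa^{-1})$ is odd in $\kappa$,
\begin{equation}\label{L}
\cH[\Omega_E]=\cL_E-\tfrac18u_{xx},\qquad \cL_E=\tfrac18u^2+b_{-1}+b_0u+\sum_lb_lm_l ,
\end{equation}
with coefficients smooth in $E$. We call $\cL_E$ the \emph{entropy density}.

For a weight $\Omega$ and points $c_j\in I_j$ denote
$$\mathcal S(\Omega,c)=\frac1\pi\int_\Sigma\gamma|\Omega|\,d\la+\int_{I_0}N|\Omega|\,d\la+\sum_{j=1}^g\int_{I_j}|N-N(c_j)|\,|\Omega|\,d\la .$$

\begin{lem}\label{trace}
For smooth admissible $u$ and constant $E$ we have $\av{\cL_E}=\mathcal S(\Omega_E,c^*)$.
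\end{lem}

\prf The function $\varphi=\Pi\Omega_E$ is real to the left of $-M-1$. At infinity it equals a real polynomial in $\la$ plus $\mathrm{const}/\la+o(1/\la)$, uniformly. Extend it to $\C_-$ by reflection and apply Cauchy's theorem in a large disc slit along $[-M-1,\infty)$. This gives
\begin{equation}\label{cauchy}
\Res\varphi=\frac1\pi\int_{-M-1}^\infty\im\varphi\,d\la .
\end{equation}
The left side is $\av{\cL_E}$.

Put $\Omega^c=y/\prod_j(\la-c_j)$. Then $-2\Omega^c=m_\theta+n_\theta$ for a point $\theta$ with $\mu_j=c_j$, so $-\Omega^c$ maps $\C_+$ to itself. Therefore $\Omega^c=-i|\Omega^c|$ on $\Sigma$, it is positive on $I_0$, and it has the sign of $\la-c_j$ on $I_j$. On $[-M-1,\infty)$ the function $\Omega_E$ is a nonnegative multiple of $\Omega^{c^*}$. It remains to substitute $\Pi=-\gamma+i\pi N$ into \eqref{cauchy}, and to subtract $N(c_j^*)$ on $I_j$ by means of \eqref{Om}. \qed

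Put $\Omega_i=\partial\Omega_E/\partial E_i$. Then $\Omega_i/y$ is rational, with at most simple poles at the $\la_l$ and at $E_i$. We have $\Omega_i=O(\kappa^{-1})$, and the integrals of $\Omega_i$ over $I_1,\dots,I_g$ vanish. Denote
$$\cB_i=\cJ[\Omega_i]-v_i\cH[\Omega_i].$$
This is a linear combination of $1,u,u_x,u_{xx},u^2,m_l,um_l$, with coefficients smooth in $E$.

\begin{lem}\label{balance}
Let $u$ be a smooth solution of \eqref{kdv} with period $1/\e$ and $H\ge-M$. Let $E=E(\e x,\e t)\in\cK$ solve \eqref{wh}. Then $\cE=\av{\cL_E}$ satisfies
$$\frac{d\cE}{dT}=-\sum_i\av{\partial_XE_i\;\cB_i}.$$
\end{lem}

\prf The conservation law for frozen $E$ gives
$$\partial_t\cH[\Omega_E]-\partial_x\cJ[\Omega_E]=\e\sum_i\bigl(\partial_TE_i\,\cH[\Omega_i]-\partial_XE_i\,\cJ[\Omega_i]\bigr).$$
Take the mean and use \eqref{wh}. \qed

\section{A lower bound for the entropy}\label{slow}

In the variable $x$, definition \eqref{D} reads $\cD=\inf\av{|u-U(\theta;E)|^2+|\theta_x-k(E)|^2}$. We use it for any period.

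\begin{lem}\label{square}
In the setting of Corollary \ref{feed}, let $u$ be admissible. Then $\frac18\av{f^2}=\mathcal S(\Omega^c,c)$.
\end{lem}

\prf Write $m_\theta$ and $n$ for $m_{\theta(x)}$ and $n_{\theta(x)}$. By Corollary \ref{feed}, $n_x=n^2-U+\la+fYn$. Hence
$$\partial_x\log(m+n)=n-m+f\,\frac{1+Yn}{m+n}.$$
For $\la\in\C_+$ we have $m+n\in\C_+$, so the left side has mean zero. Thus $\Pi-\tilde\Pi=\av{f\Xi}$, where
$$\tilde\Pi=\Bigl\langle n+f\,\frac{1+Yn}{m_\theta+n}\Bigr\rangle,\qquad \Xi=\frac{(1+Yn)(m_\theta-m)}{(m+n)(m_\theta+n)}.$$

We first study $\tilde\Pi$. In the interior of $\Sigma$ we have $m_\theta+n=2i\im n$. The real part of the expression being averaged is then $\frac12\partial_x\log\im n$, so $\re\tilde\Pi=0$ there. Put $\hat n=1/(n+i)$. Subtracting $\partial_x\log(n+i)$ under the mean gives
$$\tilde\Pi=\Bigl\langle i+(1+U-\la)\hat n-\frac f{2y}\bigl(F+(F-K+2iG)Y\hat n\bigr)\Bigr\rangle .$$
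By (iii), $\hat n$ and $Y\hat n$ are continuous in $\overline{\C_+}$. So $\tilde\Pi$ is analytic across the gaps and $y\tilde\Pi$ is locally bounded. In a gap, the imaginary part of the last expression under the mean is $-\partial_x\arg(n+i)$. Its integral over a period is a multiple of $\pi$. Hence $\im\tilde\Pi$ is constant on each gap, and it is zero on $I_0$, where $n$ is finite.

Next put $\hat m=1/(m+i)$ and $\hat m_\theta=1/(m_\theta+i)$. Then
$$\Xi=\frac{(\hat n^2-Y\hat n)(\hat m-\hat m_\theta)}{(\hat m+\hat n-2i\hat m\hat n)(\hat m_\theta+\hat n-2i\hat m_\theta\hat n)}.$$
All functions here are analytic near $c_j$. At $c_j$ we have $\hat m=\hat m_\theta$, and the denominator is nonzero because $\mathbf e$ and $\mathbf e^*$ span different lines. Therefore $\Pi-\tilde\Pi$ is analytic near $c_j$ and vanishes at $c_j$. Consequently $\im(\Pi-\tilde\Pi)=\pi(N-N(c_j))$ on $I_j$.

Finally, \eqref{ser} and $Yn=O(\kappa^{-1})$ give $8\kappa^3\Xi\to f$ uniformly as $\la\to-\infty$. The function $\tilde\Pi$ is a convergent Laurent series in $\kappa^{-1}$, and $\Pi$ has a uniform asymptotic expansion. So
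$$\varphi=(\Pi-\tilde\Pi)\,\Omega^c=\frac{\av{f^2}}{8\kappa^2}+o(\kappa^{-2})$$
uniformly in $\overline{\C_+}$. This function is locally bounded, so \eqref{cauchy} applies to it. The signs of $\Omega^c$ found in Lemma \ref{trace} give the result. \qed

\begin{thm}\label{coer}
There is $C_0$ such that $\cD(u;E)\le C_0\av{\cL_E}$ for every constant $E\in\cK$ and every admissible $u$ of any period.
\end{thm}

\prf By \eqref{contr}, both sides are continuous under mollification of $w$. So we may assume that $u$ is smooth. Put $\cE=\av{\cL_E}$; it is nonnegative by Lemma \ref{trace}. By \eqref{L} and \eqref{apr}, $\av{u^2}\le C(1+\cE)$. A constant path gives $\cD\le C(1+\cE)$. Hence it suffices to treat $\cE\le\delta_0$, where $\delta_0\le1$ is a small constant.

Choose $\delta>0$, uniformly on $\cK$, so that $[c_j^*-3\delta,c_j^*+3\delta]\subset I_j$. Put $J_j=[c_j^*-2\delta,c_j^*+2\delta]$, and let $N_j$ be the increment of $N$ on $J_j$. Since $N$ is monotone, the part of $\mathcal S(\Omega_E,c^*)$ over $I_j\setminus J_j$ gives $N_j\le C\cE$. By \eqref{ids}, the measure of $J_j\cap\spec H$ is at most $CN_j$. This is less than $\delta$ if $\delta_0$ is small. By Fubini's theorem,
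$$\int_{J_j}\int_{J_j}\frac{|N(\la)-N(c)|}{|\la-c|}\,d\la\,dc\le CN_j .$$
So there is $c_j\notin\spec H$ with $|c_j-c_j^*|\le\delta$ for which the inner integral is at most $CN_j$.

On $J_j$ we have $|\Omega^c|\le C/|\la-c_j|$. On the rest of $[-M-1,\infty)$ we have $|\Omega^c|\le C|\Omega_E|$. Also $|N-N(c_j)|\le|N-N(c_j^*)|+N_j$. Therefore $\mathcal S(\Omega^c,c)\le C\cE$, and Lemma \ref{square} gives $\av{f^2}\le C\cE$. The field $Y$ is uniformly bounded for our $E$ and $c$, so the path of Corollary \ref{feed} gives the required bound. \qed

From now on $0<\e\le1$, the potential $u$ is smooth with period $1/\e$, and
\begin{equation}\label{class}
H\ge-M,\qquad\av{u^2}\le M^2 .
\end{equation}
Unless it is declared constant, $E\in\cK$ is a smooth function of $X=\e x$ with period $1$. Constants may also depend on its derivatives.

\begin{lem}\label{lower}
There is $C_1>0$ such that $\cD(u;E)\le C_1\av{\cL_E}+C\e^{1/2}$.
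\end{lem}

\prf Put $B=1+w^4+\sum_l\cosh s_l$. By \eqref{apr}, $\av B\le C$. Cut the circle into $\nu=\lfloor\e^{-1/2}\rfloor$ equal arcs. Their length lies between $\e^{-1/2}$ and $2\e^{-1/2}$. After a translation of the partition, the sum of the values of $B$ at the endpoints is at most $C\nu$.

Consider one arc $[a,b]$, and let $E^a=E(\e a)$. Continue $w$ and $s_l$ from $[a,b]$ linearly over $[b,b+1]$ to their values at $a$, and then periodically. Denote the results by $\tilde w$ and $\hat s_l$. The potential $\tilde u=\tilde w_x+\tilde w^2-M-1$ is admissible and equals $u$ on $[a,b]$.

On $[a,b]$ the pair $\tilde w,\hat s_l$ solves \eqref{sinh}. On $[b,b+1]$ the residual of this equation, as well as $\tilde u^2$ and $|\tilde w-a_le^{\hat s_l}|$, is at most $C(B(a)+B(b))$. Applying \eqref{contr} to the Weyl functions of $\tilde u$, we obtain
$$\Bigl|\int_a^{b+1}\cL_{E^a}(\tilde u)\,dx-\int_a^b\cL_{E^a}(u)\,dx\Bigr|\le C(B(a)+B(b)).$$
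By Theorem \ref{coer} there is a path $\theta$ on $[a,b]$ with
$$\int_a^b\bigl(|u-U(\theta;E^a)|^2+|\theta_x-k(E^a)|^2\bigr)dx\le C_0\int_a^b\cL_{E^a}(u)\,dx+C(B(a)+B(b)).$$

Sum over the arcs and multiply by $\e$. The endpoint terms give $O(\e\nu)=O(\e^{1/2})$. Since $|E-E^a|\le C\e^{1/2}$, replacing $\cL_{E^a}$ by $\cL_E$ costs $O(\e^{1/2})$, by \eqref{L} and \eqref{apr}. To join the paths, add a linear function of bounded slope to $\theta$ on the last unit interval of each arc. This change and the replacement of $E^a$ by $E$ multiply the left side by at most a constant and add $O(\e^{1/2})$. \qed

\section{The first variation of the conservation laws}\label{svar}

In the next two lemmas $E$ is constant. Consider the solution $U(\theta+kx+\omega t)$. A \emph{variation} is a collection of smooth functions $\delta u,\delta m_l$ on an interval which satisfy
\begin{equation}\label{linric}
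\partial_x\delta m_l+2m_\theta(\la_l)\,\delta m_l-\delta u=0 .
\end{equation}
Their $t$-derivatives are defined by linearizing \eqref{kdv} and \eqref{ric}. Variations obtained by changing $\theta$ are called \emph{tangent}.

A \emph{linear expression} is a finite combination of $\delta u$, $\delta m_l$ and their $x$-derivatives, with coefficients smooth on $\T^g$ and in $E$. We say that it \emph{extends} a function $W$ on $\T^g$ if it equals $\delta W$ on tangent variations.

\begin{lem}\label{first}
Let $\cB$ be $\cH[\Omega_E]$ or one of the $\cB_i$. There are smooth functions $W_1,W_2$ on $\T^g$ and linear expressions $\alpha_1,\alpha_2$ extending them such that
$$\cB=\partial_tW_1+\partial_xW_2\ \text{ on the torus},\qquad \delta\cB=\partial_t\alpha_1+\partial_x\alpha_2\ \text{ for all variations}.$$
For $\cB=\cH[\Omega_E]$ one can take $W_1=\alpha_1=0$.
\end{lem}

\prf Let $\Omega=y\rho$ be $\Omega_E$ or $\Omega_i$. Let $2e$ be the residue of $\rho$ at $E_i$, so that $e=0$ in the first case. Put
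$$W=\frac12\sum_l(\res_{\la_l}\Omega)\log|F(\la_l)|-\frac12\sum_j\int^{\mu_j}\rho(\mu)\,G\,d\mu ,$$
where the $j$-th integral is taken along the $j$-th oval, on which $G=\pm y$. The integrands are smooth forms with zero periods, so $W$ is smooth on $\T^g$. The residue computations below are done for $\mu_j$ in the open gaps and extend by continuity.

By \eqref{Fflow}, on the torus
$$\chi=\tfrac12d\log F-\frac yF\bigl(dx+(2u+4\la)dt\bigr),\qquad d\mu_j=-\frac{2G(\mu_j)}{F_\la(\mu_j)}\bigl(dx+(2u+4\mu_j)dt\bigr).$$
Multiply the first formula by $\Omega$ and apply $\Res$. The first term is odd in $\kappa$ and contributes nothing at infinity. The second term is rational, and its other poles are the $\mu_j$. Since $R(\mu_j)=-G(\mu_j)^2$, we get
\begin{equation}\label{zero}
\chi[\Omega]=dW .
\end{equation}

Equations \eqref{ric} say that $\A\mathbf e-d\mathbf e=\chi\mathbf e$ for $\mathbf e=(1,m)^\top$. Linearize this and take the determinant with $\mathbf e^*$. Since $\det(\mathbf e^*,\mathbf e)=-2y/F$, formula \eqref{pol2} gives
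$$\delta\chi=-\frac{\cQ(A,\delta\A)}{2y}+d\Bigl(\frac{F\,\delta m}{2y}\Bigr).$$
This holds at the $\la_l$, and at infinity as an identity of formal series. The polarization $\cQ(A,\delta\A)$ is a polynomial in $\la$. Hence
\begin{equation}\label{one}
\delta\chi[\Omega]=e\,\cQ(A,\delta\A)\big|_{\la=E_i}+d\ell,\qquad \ell=\tfrac12\Res(\rho F\,\delta m).
\end{equation}
For a tangent variation, $F\delta m=(\delta G-G\,\delta F/F)+y\,\delta F/F$. The bracket has residue $G(\mu_j)\delta\mu_j$ at $\mu_j$. The same computation as for \eqref{zero} yields
\begin{equation}\label{tan}
\ell+e\,\sigma_0=\delta W,\qquad \sigma_0=(\delta G-G\,\delta F/F)\big|_{\la=E_i}.
\end{equation}
For $e=0$, the $dx$-components of \eqref{zero} and \eqref{one}, together with \eqref{tan}, prove the lemma for $\cH[\Omega_E]$.

Now let $\Omega=\Omega_i$ and $\xi=dx+v_i\,dt$, so that $\xi\wedge\chi[\Omega_i]=\cB_i\,dx\wedge dt$. Write the solution from (v) as $\Psi=\Phi\,e^{px+qt}$. By (iv),
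$$\vartheta=p\,dx+q\,dt=p_1z\,\xi+O(z^2),\qquad p_1\ne0 .$$
The form $\det(\Psi,\delta\A\,\Psi)$ is closed, by the linearized compatibility condition. So $\beta=\det(\Phi,\delta\A\,\Phi)$ satisfies $d\beta+2\vartheta\wedge\beta=0$. For a tangent variation we have $\det(\Psi,\delta\A\,\Psi)=d\det(\Psi,\delta\Psi)$, that is,
$$\beta=d\sigma+2\sigma\vartheta,\qquad\sigma=\det(\Phi,\delta\Phi).$$
Both $\beta$ and $\sigma$ are quadratic in $\phi$, so their coefficients are functions on $\T^g$. At $z=0$ we have $(F,G,K)=(\phi^2,\phi\phi_x,\phi_x^2)$. Hence $\beta|_{z=0}=\cQ(A,\delta\A)|_{\la=E_i}$ and $\sigma|_{z=0}=\sigma_0$.

By (ii), there is a vector of linear expressions in $\delta u$ which equals $\delta\theta$ on tangent variations. Substitute it for $\delta\theta$ in $\sigma$, so that $\sigma$ and $\sigma_0$ become defined on all variations. Put
$$\tilde\beta=\beta-d\sigma-2\sigma\vartheta=\tilde\beta_0+z\tilde\beta_1+\cdots .$$
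This form vanishes on tangent variations, and $d\tilde\beta+2\vartheta\wedge\tilde\beta=0$ because $\vartheta$ has constant coefficients. The coefficient of $z$ in this equation is
$$d\tilde\beta_1+2p_1\,\xi\wedge\tilde\beta_0=0 .$$
By \eqref{one}, $\delta\chi[\Omega_i]=e\tilde\beta_0+d(\ell+e\sigma_0)$. Therefore
$$\delta\cB_i\,dx\wedge dt=-d\Bigl(\frac e{2p_1}\tilde\beta_1+(\ell+e\sigma_0)\,\xi\Bigr).$$
By \eqref{tan}, the form in parentheses equals $\delta W\,\xi$ on tangent variations. By \eqref{zero}, $\cB_i\,dx\wedge dt=-d(W\xi)$ on the torus. Taking real parts, we obtain the lemma with $W_1=W$ and $W_2=-v_iW$. \qed

No division by combinations of $k$ or $\omega$ occurs in this proof. This is why resonances play no role.

We now pass from variations to finite perturbations. Put
$$\mathcal Y=L^2(-1,1)^{2g+1},\qquad\mathcal X=H^{-3}(-1,1)^{2g+1}.$$
Let $\bu=\bu(x,t)\in\mathcal Y$ be the restriction of $(u,m_1,\dots,m_{2g})(x+\cdot,t)$ to $(-1,1)$. Let $\bq_\theta$ be the same object for the potential $U(\theta+k\,\cdot\,;E)$. Denote $\mathsf d=\min_\theta\|\bu-\bq_\theta\|_{\mathcal Y}$. Fix $\varphi\in C_c^\infty(-1,1)$ with integral $1$, and write $\overline{\cB}(x)=\int\varphi(r)\cB(x+r)\,dr$.

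\begin{lem}\label{corr}
Let $\cB$ be as in Lemma \ref{first}. There are smooth functions $\cC_1,\cC_2$ of $(E,\bu)\in\cK\times\mathcal X$, bounded together with their derivatives, such that every smooth periodic solution of \eqref{kdv} with $H\ge-M$ satisfies
$$\bigl|\overline{\cB}-\partial_t\cC_1(E,\bu)-\partial_x\cC_2(E,\bu)\bigr|\le C\,\mathsf d^2 .$$
For $\cB=\cH[\Omega_E]$ we have $\cC_1=0$.
\end{lem}

\prf By (ii), the points $\bq_\theta$ form a compact submanifold of the Hilbert space $\mathcal X$. On a tubular neighborhood of it let $\bq_{\theta(\bu)}$ be the nearest point to $\bu$. Averaging against $\varphi$ turns $W_n$ into a function $\overline W_n(\theta)$ and $\alpha_n$ into a functional $\overline\alpha_n(\theta)\in\mathcal X^*$, for $n=1,2$. Put
$$\cC_n=\overline W_n(\theta)+\overline\alpha_n(\theta)[\bu-\bq_\theta],\qquad\theta=\theta(\bu),$$
and multiply by a smooth cutoff in $\|\bu-\bq_\theta\|_{\mathcal X}^2$ which equals $1$ near the torus. All this can be done smoothly and uniformly in $E$. Since $\alpha_n$ extends $W_n$, on the torus we have $\cC_n=\overline W_n$ and $\cC_n'=\overline\alpha_n$. The prime denotes the derivative in $\bu$.

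Equations \eqref{kdv} and \eqref{ric} have the form $\partial_t\bu=\mathcal N(\bu)$, where $\mathcal N:\mathcal Y\to\mathcal X$ is a continuous polynomial map of degree two. The function $\overline{\cB}$ is a continuous polynomial of degree two on $\mathcal Y$. So the quantity to be estimated is the value of the smooth function
$$\mathcal R(\bu)=\overline{\cB}(\bu)-\cC_1'(\bu)[\mathcal N(\bu)]-\cC_2'(\bu)[\partial\bu]$$
on $\mathcal Y$, where $\partial$ is differentiation on $(-1,1)$. Its second derivative is bounded on bounded sets, and $|\mathcal R|\le C(1+\|\bu\|_{\mathcal Y}^2)$. The last bound proves the lemma when $\mathsf d\ge1$.

Lemma \ref{first} gives $\mathcal R(\bq_\theta)=0$. The vectors $\mathcal N(\bq_\theta)=\omega\cdot\partial_\theta\bq_\theta$ and $\partial\bq_\theta=k\cdot\partial_\theta\bq_\theta$ are tangent to the torus. So the second derivatives of $\cC_n$ enter $\mathcal R'(\bq_\theta)$ only through the $\theta$-derivatives of $\overline\alpha_n$. It follows that, for arbitrary smooth $\delta\bu$, the value $\mathcal R'(\bq_\theta)[\delta\bu]$ is the $\varphi$-average of the linear expression $\delta\cB-\partial_t\alpha_1-\partial_x\alpha_2$.

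Let $\varrho_l$ be the left side of \eqref{linric}. Any linear expression can be written in terms of the jets of $\delta u$ and $\varrho_l$ and the values of $\delta m_l$. Ours vanishes whenever all $\varrho_l\equiv0$, so it contains only the jets of the $\varrho_l$. Integrating by parts, we get
$$\mathcal R'(\bq_\theta)[\delta\bu]=\sum_l\int_{-1}^1h_l\,\varrho_l\,dr$$
with uniformly bounded $h_l$. For $\delta\bu=\bu-\bq_\theta$ the Riccati equations give $\varrho_l=-(\delta m_l)^2$. So this term is $O(\|\bu-\bq_\theta\|_{\mathcal Y}^2)$, and Taylor's formula settles the case $\mathsf d\le1$. \qed

We return to slowly varying $E$, and compute $\mathsf d(x)$ with the value $E(\e x)$.

\begin{lem}\label{window}
Under \eqref{class} we have $\av{\mathsf d^2}\le C(\cD(u;E)+\e^2)$.
\end{lem}

\prf Take any path $\theta$, and put $f=u-U(\theta;E)$, $\eta=\theta_x-k(E)$. Multiply the equation $w_x+w^2-U-M-1=f$ by $\zeta=(w-\tau)_+$ and take the mean. Where $\zeta>0$ we have $w^2-U-M-1\ge2\tau\zeta$. Hence $\av{\zeta^2}\le C\av{f^2}$.

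Let $\mathsf m=m_{\theta(x)}(\la_l)$, computed with $E(\e x)$. Since $U\ge-M$, comparison with a constant potential gives $\mathsf m\le-\sqrt{-\la_l-M}\le-2\tau-1$. The difference $\Delta=m_l-\mathsf m$ satisfies
$$\Delta_x=h-(m_l+\mathsf m)\Delta,\qquad|h|\le C(|f|+|\eta|+\e).$$
Multiplying by $\min(\Delta,1)$, we get
$$\av{-(m_l+\mathsf m)\,\Delta\min(\Delta,1)}\le\av{|h||\Delta|}.$$
Where $m_l\le2\tau$, we have $-(m_l+\mathsf m)\ge1$ and $\Delta\le C$. The integrand on the left is then at least $\Delta^2/C$. Where $m_l>2\tau$, the inequality $w>m_l$ gives $\zeta\ge\max(\tau,m_l/2)$. There $0<\Delta\le C\zeta$, and the integrand is at least $-C\zeta^2$. Consequently $\av{\Delta^2}\le C\av{h^2+f^2}$.

Finally, for $|r|\le1$,
$$|\theta(x+r)-\theta(x)-k(E(\e x))\,r|\le\int_{x-1}^{x+1}|\eta|+C\e .$$
Comparing $\bu(x)$ with $\bq_{\theta(x)}$ and averaging in $x$ gives $\av{\mathsf d^2}\le C(\av{f^2+|\eta|^2}+\e^2)$. Take the infimum over $\theta$. \qed

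\section{The Whitham equations as a limit of the KdV equation}

We can now state and prove the main result.

\begin{thm}\label{main}
Let $g\ge1$ and $M>0$. Let $E$ be a smooth solution of \eqref{wh} on $(\R/\mathbb Z)\times[0,T_*]$ with $E_0<\dots<E_{2g}$ everywhere. There is a constant $C$, depending only on $E$, $T_*$ and $M$, with the following property. For $0<\e\le1$, every smooth real solution of \eqref{kdve} on $\R/\mathbb Z$ with $|u(X,0)|\le M$ satisfies
$$\cD\bigl(u(\cdot,T);E(\cdot,T)\bigr)\le C\Bigl(\cD\bigl(u(\cdot,0);E(\cdot,0)\bigr)+\e^{1/2}\Bigr),\qquad0\le T\le T_* .$$
\end{thm}

\prf Let $\cK$ be the range of $E$, and increase $M$ so that $|U|\le M$. The spectrum and $\av{u^2}$ are conserved, so \eqref{class} holds at all times. By \eqref{apr}, the means of $|u|$, $u^2$, $|m_l|$ and $|um_l|$ are bounded.

Let $\cB$ be as in Lemma \ref{corr}, and let $a(X,T)$ be smooth. Compute $\overline{\cB}(x)$ with $E$ frozen at the point $x$. Moving the derivatives and the convolution onto the slowly varying coefficients shows that $\av{a\cB}=\av{a\overline{\cB}}+O(\e)$. The derivatives of $\cC_n$ at frozen $E$ differ from the total derivatives by $O(\e)$. Therefore Lemmas \ref{corr} and \ref{window} give
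\begin{equation}\label{repl}
\av{a\cB}=\e\frac d{dT}\av{a\,\cC_1}+O(\cD+\e).
\end{equation}

Take $a=1$ and $\cB=\cH[\Omega_E]$. We obtain $\cE(0)\le C(\cD(0)+\e)$. Next take $a=\partial_XE_i$ and $\cB=\cB_i$, and substitute \eqref{repl} into Lemma \ref{balance}. Since the functions $\cC_1$ are bounded, integration in time gives
$$\cE(T)\le C(\cD(0)+\e)+C\int_0^T\cD(T')\,dT' .$$
By Lemma \ref{lower}, $\cD(T)\le C_1\cE(T)+C\e^{1/2}$. Gronwall's inequality completes the proof. \qed

This solves Problem 1.

\section{Applications}

\subsection{Modulated initial data}
System \eqref{wh} is diagonal with real smooth speeds. So every smooth periodic $E(X,0)$ with distinct entries generates a solution to which Theorem \ref{main} applies for some $T_*>0$. Put
\begin{equation}\label{data}
u^\e(X,0)=U\Bigl(\frac1\e\int_0^Xk(E(X',0))\,dX'+\theta_\e(X);E(X,0)\Bigr)+f_\e(X).
\end{equation}
Here $\theta_\e$ is any phase shift with uniformly bounded derivative which makes the phase a smooth map $\R/\mathbb Z\to\T^g$. The functions $f_\e$ are smooth, periodic and uniformly bounded, with $\|f_\e\|_{L^2}=O(\e^{1/4})$.

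\begin{cor}
For the data \eqref{data} and each $T\le T_*$ there is a phase $\theta^\e:\R/\mathbb Z\to\T^g$ such that
$$\|u^\e(\cdot,T)-U(\theta^\e;E(\cdot,T))\|_{L^2}+\|\e\theta^\e_X-k(E(\cdot,T))\|_{L^2}\le C\e^{1/4}.$$
\end{cor}

\prf The phase in \eqref{data} shows that $\cD(0)\le C\e^{1/2}$. \qed

\subsection{The weak limit}

\begin{cor}
Let $u^\e$ be solutions as in Theorem \ref{main} with $\cD(0)\to0$ as $\e\to0$. Then $u^\e(\cdot,T)$ converges weakly in $L^2$ to $\bar U(E(\cdot,T))$ for every $T\le T_*$.
\end{cor}

\prf Put $V=-2k\cdot\partial_\theta\log\Theta$. By (i), along any path $\theta$,
$$U(\theta;E)-\bar U(E)=\e\,\partial_X\bigl(V(\theta;E)\bigr)+O(|\e\theta_X-k|+\e).$$
Choose a nearly optimal path in \eqref{D}, integrate against a smooth function, and apply Theorem \ref{main}. \qed

\section{Examples}

\subsection{$g=0$}
This degenerate case shows the mechanism in closed form. There are no points $\la_l$, and $U=E_0$, $v_0=6E_0$, $\Omega_E=\sqrt{E_0-\la}$. Formula \eqref{ser} gives
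$$\cL_E=\tfrac18(u-E_0)^2,\qquad\cB_0=-\tfrac34(u-E_0)^2+\tfrac14u_{xx}.$$
Lemma \ref{balance} becomes the classical energy identity which compares \eqref{kdve} with the Hopf equation before breaking.

\subsection{$g=1$}
Let $\mathsf K,\mathsf E$ be the complete elliptic integrals with squared modulus $(E_2-E_1)/(E_2-E_0)$. With a suitable origin of $\theta$,
$$U=E_0+E_1-E_2+2(E_2-E_1)\operatorname{sn}^2(2\mathsf K\theta),\qquad k=\frac{\sqrt{E_2-E_0}}{2\mathsf K}.$$
Moreover $\omega=2(E_0+E_1+E_2)k$ and $v_i=\partial_{E_i}\omega/\partial_{E_i}k$. The entropy combines four conserved densities, namely $u^2,u,m_1,m_2$. Theorem \ref{main} justifies the original equations of \cite{Wh} for cnoidal waves of arbitrary amplitude. The weak limit of the solution is
$$\bar U=E_0+E_1-E_2+2(E_2-E_0)(1-\mathsf E/\mathsf K).$$

\end{document}
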